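# L-BFGS converges on smooth convex functions, with polynomial complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The convergence theory of the limited-memory BFGS method dates from 1989. It requires strong convexity, and for condition number $\kappa$ and memory $m$ it gives iteration bounds of order $\kappa^{m+O(1)}$. We prove that standard L-BFGS, with any Wolfe line search and no safeguards, converges on every smooth convex function with a bounded level set. It needs $O(m^2\varepsilon^{-3})$ iterations in general and $O(m\kappa^{3/2}\log(1/\varepsilon))$ under strong convexity. A one-line change of the initial scaling improves these bounds to $O(m/\varepsilon)$ and $O(m\kappa\log(1/\varepsilon))$. For fixed $m$, we show that no scaling rule does better. The upper bounds also hold for inexact proximal L-BFGS, and give linear convergence on the Lasso and on $\ell_1$-regularized logistic regression for arbitrary data matrices.

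## 1. Introduction

Byrd, Nocedal and Oztoprak [3] minimize $f(x)+\omega\|x\|_1$ by inexactly minimizing a sequence of piecewise quadratic models. Their global convergence theorem assumes that the model Hessians are uniformly positive definite. Their best method for logistic regression uses L-BFGS matrices, and one of their test problems has more variables than data points. There $f$ is not strongly convex, and nothing guarantees the assumption. The same gap is present in the theory of L-BFGS for smooth problems. We close it in both settings.

### The method

For a pair of vectors $(s,y)$ with $\rho=s^\top y>0$, define

$$
\ell=\frac{\|y\|^2}{\rho},\qquad
T(H)=\Big(I-\frac{sy^\top}{\rho}\Big)H\Big(I-\frac{ys^\top}{\rho}\Big)+\frac{ss^\top}{\rho}.
$$

Given pairs $(s_j,y_j)$, $j\ge0$, write $\rho_j,\ell_j,T_j$ for these objects. The L-BFGS matrices with memory $m\ge1$ and scalings $\sigma_j>0$ are

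$$
H_j=\mathcal T_j(I/\sigma_j),\qquad B_j=H_j^{-1},\qquad
\mathcal T_j=T_{j-1}\circ\cdots\circ T_{\max(0,j-m)},
$$

where $\mathcal T_0$ is the identity map. We consider three scaling rules:

- **Standard** [11]: $\sigma_{j+1}=\ell_j$.
- **Fixed** [14]: $\sigma_j=\sigma_0$.
- **Rate-limited** (introduced here): $\sigma_{j+1}=\max\{\ell_j,\,2^{-1/m}\sigma_j\}$.

For smooth $f$, with $g_k=\nabla f(x_k)$, L-BFGS sets $d_k=-H_kg_k$, $s_k=\alpha_kd_k$, $x_{k+1}=x_k+s_k$ and $y_k=g_{k+1}-g_k$. The step length satisfies the Wolfe conditions, with $0<c_1<c_2<1$:

$$
f(x_{k+1})\le f(x_k)+c_1g_k^\top s_k,\qquad g_{k+1}^\top d_k\ge c_2\,g_k^\top d_k .
$$

### Previous results

For full-memory BFGS, Powell [15] proved convergence on $C^2$ convex functions with bounded level sets. Building on the potential function of Byrd and Nocedal [2], Jin, Jiang and Mokhtari [9] obtained $O(\kappa\log(1/\varepsilon))$ iterations under strong convexity. Ding, Jin, Yang and Zhou [6] recently obtained $O(1/\varepsilon)$ without it. These proofs track the trace and determinant along a single chain of updates. L-BFGS breaks that chain every time it discards a pair.

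For L-BFGS, Liu and Nocedal [11] proved linear convergence under strong convexity by bounding the condition number of each $B_j$ separately. Later estimates of this kind [7, 13, 19] are independent of the dimension but remain exponential in the memory: they give $\kappa^{m+O(1)}\log(1/\varepsilon)$ iterations at best. They give nothing for merely convex functions.

Analyses of proximal quasi-Newton methods [3, 10, 17] likewise assume a lower eigenvalue bound or modify the matrices. L-BFGS can fail on smooth nonconvex functions [5] and on nonsmooth convex ones [1]. To my knowledge, neither its convergence on general smooth convex functions nor a bound polynomial in both $m$ and $\kappa$ was known.

### Results

Let $f:\mathbb R^n\to\mathbb R$ be convex and $C^1$, and let $S$ be the sublevel set of the objective at $x_0$. We assume

$$
\|\nabla f(x)-\nabla f(x')\|^2\le L\,\langle\nabla f(x)-\nabla f(x'),\,x-x'\rangle\qquad(x,x'\in S).\tag{1}
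$$

This holds if $\nabla f$ is $L$-Lipschitz on $\mathbb R^n$. It also holds for some $L$ in Powell's setting, where $f\in C^2$ and $S$ is bounded. Enlarging $L$ if necessary, we assume $\sigma_0\le L$.

Let $G_k$ be the optimality gap at $x_k$. For $0<\varepsilon<G_0$, put $K(\varepsilon)=\sup\{k:G_k>\varepsilon\}$.

**Theorem 1.** *L-BFGS with the standard scaling and arbitrary Wolfe steps satisfies*

$$
K(\varepsilon)=
\begin{cases}
O\big(m^2(LR^2/\varepsilon)^3\big)&\text{if }\operatorname{diam}S\le R,\\[2pt]
O\big(m\,\kappa^{3/2}\log(G_0/\varepsilon)\big)&\text{if $f$ is $\mu$-strongly convex and }\kappa=L/\mu .
\end{cases}
$$

*With the rate-limited scaling, the bounds are $O(mLR^2/\varepsilon)$ and $O(m\kappa\log(G_0/\varepsilon))$, plus $2m\log(L/\sigma_0)$. The implied constants depend only on $c_1$ and $c_2$.*

In particular, Powell's theorem holds for unmodified L-BFGS with every memory size. Theorem 1 is a special case of Theorem 5, which treats composite objectives and gives explicit constants.

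**Theorem 2.** *Let $m\ge1$ and $\kappa\ge2\cdot10^4(m+1)^2$. There exist a $\mu$-strongly convex function on $\mathbb R^{m+2}$ with $L$-Lipschitz gradient, where $L/\mu=\kappa$, and a starting point with the following property. For every choice of scalings $\sigma_j>0$, L-BFGS with memory $m$ and exact line searches satisfies*

$$
G_k\ge\frac{G_0}{520(m+1)}\Big(1-\frac{10^4(m+1)}{\kappa}\Big)^{2k}\qquad\text{for all }k.
$$

*These exact steps satisfy the Wolfe conditions whenever $c_1\le1/2$.*

Thus, for fixed $m$, the best worst-case dependence on $\kappa$ over all scaling rules is exactly linear. In particular, L-BFGS does not attain the accelerated $\sqrt\kappa$ rate.

The upper bounds do not use any estimate of the smallest eigenvalue of $B_j$. As in Powell's proof, a short step decreases $\det H$. The new ingredient is that discarding the oldest pair increases $\det H$ by at most a factor $1+\ell/\sigma$, whatever the later pairs are. It follows that the steps cannot be short on average.

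## 2. A determinant inequality for limited memory

This section applies to any sequence of pairs with $\rho_j>0$. We use the classical identities, valid for $B=H^{-1}\succ0$:

$$
T(H)^{-1}=B-\frac{Bss^\top B}{s^\top Bs}+\frac{yy^\top}{\rho}\succ0,
\qquad
\det T(H)=\frac{s^\top Bs}{\rho}\,\det H.\tag{2}
$$

A composition $\mathcal T$ of $r$ updates has the form

$$
\mathcal T(H)=MHM^\top+C,\qquad C\succeq0,\quad\operatorname{rank}C\le r,\tag{3}
$$

with $M$ and $C$ independent of $H$. Hence $\mathcal T$ preserves the semidefinite order, and $\mathcal T(cH)\preceq c\,\mathcal T(H)$ for $c\ge1$.

We also use the implication

$$
0\prec X\preceq Y\preceq cX,\quad\operatorname{rank}(Y-X)\le r
\quad\Longrightarrow\quad
\det X\le\det Y\le c^r\det X.\tag{4}
$$

Indeed, the eigenvalues of $X^{-1/2}YX^{-1/2}$ lie in $[1,c]$, and at most $r$ of them differ from $1$.

**Lemma 3 (the cost of discarding a pair).** *Let $T$ be the update for a pair $(s,y)$, and let $\mathcal T$ be any composition of updates, possibly empty. For every $\sigma>0$,*

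$$
\det\mathcal T(I/\sigma)\le(1+\ell/\sigma)\,\det\mathcal T\big(T(I/\sigma)\big).
$$

*Proof.* Put $X=(\sigma I+yy^\top/\rho)^{-1}$. Then $X\preceq I/\sigma\preceq(1+\ell/\sigma)X$, and $I/\sigma-X$ has rank one. By (3),

$$
\mathcal T(X)\preceq\mathcal T(I/\sigma)\preceq(1+\ell/\sigma)\,\mathcal T(X),
$$

and $\mathcal T(I/\sigma)-\mathcal T(X)$ has rank at most one. So (4) gives $\det\mathcal T(I/\sigma)\le(1+\ell/\sigma)\det\mathcal T(X)$.

By (2), $X\preceq T(I/\sigma)$. Therefore $\mathcal T(X)\preceq\mathcal T(T(I/\sigma))$, and the claim follows. ∎

**Proposition 4.** *Let $q_j=s_j^\top B_js_j/\rho_j$ and $N\ge0$.*

*(a) For arbitrary scalings and every $\sigma>0$,*

$$
\prod_{j<N}q_j\Big(1+\frac{\ell_j}{\sigma}\Big)\max\Big\{1,\frac{\sigma}{\sigma_j}\Big\}\ge1 .
$$

*(b) For the standard scaling and every $\sigma>0$,*

$$
\prod_{j<N}q_j\Big(1+\max\Big\{\frac{\ell_j}{\sigma},\frac{\sigma}{\ell_j}\Big\}\Big)\ge\min\Big\{1,\frac{\sigma_0}{\sigma}\Big\}.
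$$

*(c) For the rate-limited scaling, $\prod_{j<N}(6q_j)\ge(\sigma_0/\sigma_N)^m$.*

*Proof.* We build reference matrices from the actual pairs and an auxiliary scaling $\sigma$. Define

$$
\Psi_j(\sigma)=\sigma^n\det\mathcal T_j(I/\sigma),\qquad
q_j(\sigma)=s_j^\top\big[\mathcal T_j(I/\sigma)\big]^{-1}s_j/\rho_j .
$$

Then $\Psi_0=1$ and $q_j(\sigma_j)=q_j$. Set $\ell_i=0$ for $i<0$.

The map $T_j\circ\mathcal T_j$ equals $\mathcal T_{j+1}$ if $j<m$, and equals $\mathcal T_{j+1}\circ T_{j-m}$ otherwise. Lemma 3 and (2) therefore give

$$
\Psi_{j+1}(\sigma)\le(1+\ell_{j-m}/\sigma)\,q_j(\sigma)\,\Psi_j(\sigma).\tag{5}
$$

Using Lemma 3 to discard all the pairs of $\mathcal T_N$, oldest first, gives

$$
1\le\Psi_N(\sigma)\prod_{i=N-m}^{N-1}(1+\ell_i/\sigma).\tag{6}
$$

(a) By (3), $H_j\preceq\max\{1,\sigma/\sigma_j\}\,\mathcal T_j(I/\sigma)$. Inverting gives $q_j(\sigma)\le\max\{1,\sigma/\sigma_j\}\,q_j$. Now multiply (5) over $j<N$ and apply (6).

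(b) Put $\sigma_{j+1}=\ell_j$ in (a), insert the extra factor $\max\{1,\sigma/\sigma_N\}\ge1$, and use

$$
(1+\ell/\sigma)\max\{1,\sigma/\ell\}=1+\max\{\ell/\sigma,\sigma/\ell\}.
$$

(c) By (3), $\Psi_{j+1}(\sigma)=\det(MM^\top+\sigma C)$ with $\operatorname{rank}C\le m$. Hence (4) and $\sigma_{j+1}\ge2^{-1/m}\sigma_j$ give

$$
\frac{\Psi_{j+1}(\sigma_{j+1})}{\Psi_{j+1}(\sigma_j)}
\le\max\Big\{1,\frac{\sigma_{j+1}}{\sigma_j}\Big\}^m
\le2\Big(\frac{\sigma_{j+1}}{\sigma_j}\Big)^m.
$$

Combine this with (5) at $\sigma=\sigma_j$, multiply over $j<N$, and apply (6) at $\sigma=\sigma_N$. The scaling rule ensures $\ell_i\le2\sigma_j$ for $j-m\le i<j$. So each of the $N$ nontrivial factors of the form $1+\ell_i/\sigma$ is at most $3$. ∎

## 3. Inexact proximal L-BFGS

Consider $\phi=f+h$, where $h$ is proper, closed and convex. Assume that $\phi$ has a nonempty set $X^*$ of minimizers, with optimal value $\phi^*$. Let $x_0\in\operatorname{dom}h$, $S=\{\phi\le\phi(x_0)\}$ and $G_k=\phi(x_k)-\phi^*$. We keep the assumptions (1) and $\sigma_0\le L$.

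Fix $\eta\in(0,1]$ and put $b=1-c_2$ and $\Lambda=(m+1)L$. Fix also $\nu\in(0,b]$. At iteration $k$, let $B$ be the L-BFGS matrix of the pairs stored so far, and define

$$
\begin{aligned}
\Delta_k(d)&=-g_k^\top d+h(x_k)-h(x_k+d),\\
Q_k(d)&=\Delta_k(d)-\tfrac12d^\top Bd,\\
P_k&=\max_d\big\{\Delta_k(d)-\tfrac\Lambda2\|d\|^2\big\}.
\end{aligned}
$$

Here $Q_k$ is the decrease of the model used in [3], and $P_k$ is the model decrease of a proximal gradient step.

**Algorithm.** While $x_k$ is not optimal:

1. Choose any $d_k$ with $Q_k(d_k)\ge\eta P_k$. Write $\Delta_k=\Delta_k(d_k)$.
2. Choose $\alpha_k>0$ and set $s_k=\alpha_kd_k$, $x_{k+1}=x_k+s_k$, $y_k=g_{k+1}-g_k$. Require
$$\phi(x_{k+1})\le\phi(x_k)-c_1\alpha_k\Delta_k .$$
If $\alpha_k<1$, require also $y_k^\top d_k\ge b\Delta_k$.
3. If $y_k^\top d_k\ge\nu\Delta_k$, store the pair and update the scaling. Otherwise leave $B$ unchanged.

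This is the successive quadratic approximation scheme of [3], with two differences. Inexactness is measured by model decrease, as in [10], and shortened steps must satisfy a curvature condition. Step 3 is the analogue of the skipping test in L-BFGS-B [20]. The threshold $\nu$ enters our bounds only logarithmically.

**Step 1 does not require knowing $L$.** All iterates lie in $S$, so $\ell_j\le L$, and $\sigma_j\le L$ under each of the three rules. By (2),

$$
B_j\preceq\hat\Lambda I\preceq\Lambda I,\qquad
\hat\Lambda=\sigma_j+\sum_{i=j-m}^{j-1}\ell_i .
$$

The proximal gradient step $\hat d$ with step size $1/\hat\Lambda$ therefore has $Q_k(\hat d)\ge P_k$. For the $\ell_1$ norm, $\hat d$ is one soft-thresholding step. Any monotone inner solver started at $\hat d$ may be stopped at any time. The exact model minimizer is admissible with $\eta=1$.

**Step 2 is always possible.** Let $\psi(\alpha)=\big(f(x_k+\alpha d_k)-f(x_k)\big)/\alpha-g_k^\top d_k$. This function is continuous and nondecreasing, and $\psi(0+)=0$. For $0<\alpha\le1$, convexity gives

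$$
\phi(x_k+\alpha d_k)-\phi(x_k)\le\alpha\big(\psi(\alpha)-\Delta_k\big),\qquad
\big(\nabla f(x_k+\alpha d_k)-g_k\big)^\top d_k\ge\psi(\alpha).
$$

If the unit step is rejected, then $\psi(1)>(1-c_1)\Delta_k$. Bisection then finds $\alpha\in(0,1)$ with $b\Delta_k\le\psi(\alpha)\le(1-c_1)\Delta_k$, and this step is acceptable.

### The general theorem

We work under either of two hypotheses.

**(B) Bounded level set.** We have $\operatorname{diam}S\le R$ and $\chi:=LR^2/\varepsilon\ge1$. In this case put

$$
W=\frac{2}{c_1\eta}\Big((m+1)\chi+\log\frac{G_0}{\varepsilon}\Big).
$$

**(G) Growth.** For some $\mu\in(0,L]$ and all $x,x'\in S$,

$$
\phi(x)-\phi^*\ge\tfrac\mu2\operatorname{dist}(x,X^*)^2,\qquad
\|\nabla f(x)-\nabla f(x')\|^2\ge\mu\langle\nabla f(x)-\nabla f(x'),x-x'\rangle .
$$

In this case put $\kappa=L/\mu$ and

$$
W=\frac{4(m+1)\kappa}{c_1\eta}\log\frac{G_0}{\varepsilon}.
$$

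Hypothesis (G) holds, in particular, if $f$ is $\mu$-strongly convex.

**Theorem 5.** *Every run of the algorithm satisfies*

$$
K(\varepsilon)\le2\big(\Gamma+2\log(b/\nu)\big)\,W+2E,
$$

*where $\Gamma$ and $E$ are as follows.*

| Scaling | Hypothesis | $\Gamma$ | $E$ |
|---|---|---|---|
| standard | (G) | $4\sqrt\kappa/b$ | $\log(L/\sigma_0)$ |
| standard | (B) | $32(m+1)\chi^2/(b^3\eta)$ | $\log(L/\sigma_0)$ |
| rate-limited | (B) or (G) | $12/b$ | $m\log(L/\sigma_0)$ |
| fixed | (B) or (G) | $4L/(b\sigma_0)$ | $0$ |

## 4. Proofs of the upper bounds

### Proof of Theorem 5

Fix $K$ with $G_K>\varepsilon$. Then $G_k>\varepsilon$ for all $k\le K$. We bound $\sum_{k<K}\alpha_k$ from above and from below.

**Part 1: $\sum_{k<K}\alpha_k\le W$.** Since $\Delta_k\ge Q_k(d_k)\ge\eta P_k$, we have

$$
G_k-G_{k+1}\ge c_1\eta\,\alpha_kP_k.\tag{7}
$$

Let $x^*$ be the minimizer nearest to $x_k$. Testing $d=t(x^*-x_k)$ and using the convexity of $f$ and $h$ gives

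$$
P_k\ge tG_k-\tfrac12\Lambda t^2\|x_k-x^*\|^2\qquad(0\le t\le1).\tag{8}
$$

Under (G), take $t=\mu/(2\Lambda)$ to get $P_k\ge\mu G_k/(4\Lambda)$. Then (7) yields

$$
c_1\eta\,\alpha_k\le4(m+1)\kappa\log(G_k/G_{k+1}).
$$

Under (B), take $t=G_k/(G_k+\Lambda R^2)$ to get $P_k\ge G_k^2/\big(2(G_k+\Lambda R^2)\big)$. Then (7) yields

$$
c_1\eta\,\alpha_k\le2\log\frac{G_k}{G_{k+1}}+2\Lambda R^2\Big(\frac1{G_{k+1}}-\frac1{G_k}\Big).
$$

In both cases, summing over $k<K$ proves the claim.

**Part 2: the stored pairs.** Let $J$ be the set of iterations $k<K$ at which a pair is stored. Proposition 4 applies to these pairs, which we now label by their iteration numbers. For $k\in J$, put

$$
\tau_k=\frac{y_k^\top d_k}{\Delta_k},\qquad
\beta_k=\max\Big\{1,\frac{b}{\tau_k}\Big\},\qquad
\xi=2\log(b/\nu).
$$

If $\alpha_k<1$, then $\beta_k=1$. Otherwise $\beta_k\le b/\nu$. In either case

$$
2\log\beta_k\le\xi\alpha_k.\tag{9}
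$$

Since $Q_k(d_k)\ge0$, we have $d_k^\top Bd_k\le2\Delta_k$. Also $\rho_k=\tau_k\alpha_k\Delta_k$. Hence

$$
q_k\le\frac{2\alpha_k}{\tau_k}\le\frac{2\beta_k\alpha_k}{b}.\tag{10}
$$

We claim that, for each row of the table, there are numbers $z_k>0$ with

$$
\prod_{k\in J}z_k\ge e^{-E},\qquad z_k\le\beta_k^2\big(\tfrac12+\Gamma\alpha_k\big).\tag{11}
$$

*Fixed scaling.* Take $z_k=(1+L/\sigma_0)q_k$. Apply Proposition 4(a) with $\sigma=\sigma_0$, and (10).

*Rate-limited scaling.* Take $z_k=6q_k$. Apply Proposition 4(c) and (10).

*Standard scaling.* Take $z_k=q_k\big(1+\max\{\ell_k/\sigma,\sigma/\ell_k\}\big)$. For any $\sigma\le L$, Proposition 4(b) gives the first inequality in (11). It remains to choose $\sigma$ so that the second holds.

Under (G), we have $\mu\le\ell_k\le L$. Choose $\sigma=\sqrt{\mu L}$. Then $z_k\le2\sqrt\kappa\,q_k$, and (10) gives (11).

Under (B), take $t=\varepsilon/(\Lambda R^2)$ in (8) to get

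$$
\Delta_k\ge\bar\Delta:=\frac{\eta\varepsilon^2}{2\Lambda R^2}.
$$

Choose

$$
\sigma=\frac{b^2\bar\Delta}{4R^2}=\frac{b^2\eta L}{8(m+1)\chi^2}\le L .
$$

By Cauchy–Schwarz, $\ell_k\ge\rho_k/\|s_k\|^2\ge\tau_k\alpha_k\bar\Delta/R^2$. The step length now cancels against the one in (10):

$$
q_k\frac{\sigma}{\ell_k}\le\frac{2\sigma R^2}{\tau_k^2\bar\Delta}=\frac{b^2}{2\tau_k^2}\le\frac{\beta_k^2}{2}.
$$

Moreover, $q_k(1+\ell_k/\sigma)\le4L\beta_k\alpha_k/(b\sigma)=\Gamma\beta_k\alpha_k$. Adding these two bounds proves (11).

**Part 3: conclusion.** From (9), (11) and $\log u\le u-1$,

$$
\log z_k\le(\Gamma+\xi)\alpha_k-\tfrac12\qquad(k\in J).
$$

If $k\notin J$, then $\alpha_k\ge1$, because every shorter step is stored. As $\Gamma\ge1$, the right-hand side is nonnegative for such $k$. Summing over all $k<K$ and using Part 1,

$$
-E\le(\Gamma+\xi)\sum_{k<K}\alpha_k-\frac K2\le(\Gamma+\xi)W-\frac K2 .
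$$

This is the stated bound. ∎

### Proof of Theorem 1

Take $h=0$, $\eta=1$ and $\nu=b$. The direction $-H_kg_k$ maximizes $Q_k$, so it satisfies Step 1. The second Wolfe condition reads $y_k^\top d_k\ge b\Delta_k$. Thus Wolfe steps satisfy Step 2, and every pair is stored. Ordinary L-BFGS is therefore a run of the algorithm.

If $\operatorname{diam}S\le R$, then $G_0\le LR^2/2$. Hence $\chi\ge1$ and $\log(G_0/\varepsilon)\le\chi$.

With the standard scaling, $\sigma_0$ affects only the length of $d_0$. After rescaling $\alpha_0$, we may take $\sigma_0=L$, so that $E=0$. All the bounds now follow from Theorem 5. ∎

### The Lasso and logistic regression

**Corollary 6.** *Let $\phi(x)=F(Zx)+\omega\|x\|_1$, where $\omega>0$, $Z$ is any matrix, and $F$ is $C^2$ and bounded below, with $\nabla^2F\succ0$. Then $G_k\to0$ R-linearly under each of the three scaling rules.*

*Proof.* We verify (G) by the standard error-bound argument, which goes back to Luo and Tseng [12]. The set $S$ is compact and convex. So (1) holds, and $\nabla^2F\succeq\gamma I$ on $ZS$ for some $\gamma>0$.

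For $x,x'\in S$, we have $\nabla f(x)-\nabla f(x')=Z^\top YZ(x-x')$ with $Y\succeq\gamma I$. The nonzero eigenvalues of $Z^\top YZ$ are bounded away from zero uniformly. This gives the second inequality in (G).

Fix $x^*\in X^*$. The polyhedral function $u(x)=h(x)-h(x^*)+\nabla f(x^*)^\top(x-x^*)$ is nonnegative, and on $S$,

$$
\phi(x)-\phi^*\ge\tfrac\gamma2\|Z(x-x^*)\|^2+u(x).
$$

The polyhedron $\{x:Zx=Zx^*,\ u(x)\le0\}$ is contained in $X^*$. Hoffman's theorem [8] bounds the distance to a nonempty polyhedron by a constant times the constraint violation. Hence $\operatorname{dist}(x,X^*)\le C\big(\|Z(x-x^*)\|+u(x)\big)$. Squaring and using $u\le G_0$ on $S$ gives the first inequality in (G). ∎

## 5. Proof of the lower bound

Conjugate gradients can converge only linearly on a quadratic if the first direction is not the negative gradient [4, 16]. We construct a slow orbit of this kind on which a memory of length $m$ is of no help. We then prepend two steps that lead L-BFGS into this orbit from an empty memory. In this section the iterates are numbered from $-2$.

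Put

$$
p=m+1,\qquad\lambda=5000/\kappa,\qquad r=1-2p\lambda,\qquad t=\sqrt{1-r^2},\qquad a=r/t .
$$

The hypothesis on $\kappa$ gives

$$
1-r\le\frac1{2p}\le\frac14,\qquad
\lambda\le\frac1{16},\qquad
4\lambda\le t^2\le4p\lambda,\qquad
1\le a\le\frac1{2\sqrt\lambda}.
$$

### A slow orbit on a quadratic

On $\mathbb R^{m+2}$, with orthonormal basis $e_0,\dots,e_p$, define an orthogonal matrix $U$ by

$$
Ue_0=re_0-te_1,\qquad Ue_i=e_{i+1}\ \ (1\le i<p),\qquad Ue_p=te_0+re_1 .
$$

Let $A=(I-rU)(I-rU^\top)$. This matrix commutes with $U$. We claim that

$$
\lambda I\preceq A\preceq4I.\tag{12}
$$

The upper bound is clear. For the lower bound, the eigenvector equations show that every eigenvalue $\zeta$ of $U$ satisfies $(\zeta-r)(\zeta^p-r)=-t^2$. Equivalently,

$$
(\zeta-1)(\zeta^p-1)=-(1-r)(\zeta^p+\zeta).
$$

With $v=|\zeta-1|$, this implies $pv^2\ge(1-r)(2-pv)$. If $pv\le1$, then $v^2\ge(1-r)/p$. Otherwise $v^2>1/p^2\ge(1-r)/p$. The corresponding eigenvalue of $A$ is $(1-r)^2+rv^2\ge2r\lambda\ge\lambda$, which proves (12).

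For $k\ge0$, define

$$
g_k=r^kU^ke_1,\qquad x_k=A^{-1}g_k,\qquad f_k=\tfrac12x_k^\top Ax_k,\qquad s_k=r^kU^{k+1}e_0/t .
$$

Since $(I-rU^\top)Ue_0=-te_1$, we have $As_k=g_{k+1}-g_k$. Hence $s_k=x_{k+1}-x_k$. The definition of $U$ also gives

$$
g_k^\top s_k=-r^{2k},\qquad s_{k+1}=-g_{k+1}+r^2s_k,\tag{13}
$$

$$
g_k^\top g_j=g_k^\top s_j=0\qquad(j\ge0,\ \ 1\le k-j\le m).\tag{14}
$$

It follows that $f_k-f_{k+1}=r^{2k}/2$ and $f_k=r^{2k}/(2t^2)$. In particular,

$$
\frac1{8p\lambda}\le f_0\le\frac1{8\lambda},\qquad\|g_k\|\le1,\qquad\|x_k\|\le\frac1\lambda.
$$

We also include the data point $(x_\infty,g_\infty,f_\infty)=(0,0,0)$.

### Two initial steps

Let $\delta=64/\lambda$ and $w=1+8a$. Define

$$
\begin{aligned}
g_{-1}&=8e_0+we_1,& s_{-1}&=-\tfrac\delta8e_0,& x_{-1}&=x_0-s_{-1},& f_{-1}&=f_0+\tfrac\delta2,\\
g_{-2}&=8e_0-\tfrac{64}{w}e_1,& s_{-2}&=-\tfrac{\delta\,g_{-2}}{\|g_{-2}\|^2},& x_{-2}&=x_{-1}-s_{-2},& f_{-2}&=f_0+\delta .
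\end{aligned}
$$

Write $y_k=g_{k+1}-g_k$ for all $k\ge-2$. Using $g_0=e_1$ and $s_0=ae_0-e_1$, we find

$$
\begin{gathered}
g_{-2}^\top s_{-2}=g_{-2}^\top s_{-1}=g_{-1}^\top s_{-1}=-\delta,\\
g_{-1}^\top s_{-2}=g_0^\top s_{-1}=0,\qquad
y_{-2}^\top s_{-1}=y_{-1}^\top s_0=0 .
\end{gathered}\tag{15}
$$

We also have $8\le\|g_{-2}\|\le12$, $\|g_{-1}\|\le17a$ and $\|s_{-1}\|,\|s_{-2}\|\le\delta/8$. Thus, for all indices $i,j\in\{-2,-1,0,\dots,\infty\}$,

$$
\|g_i-g_j\|\le18/\sqrt\lambda,\qquad\|x_i-x_j\|\le18/\lambda.\tag{16}
$$

### Interpolation

Let $D_{ij}=f_i-f_j-g_j^\top(x_i-x_j)$, and set $L=100$ and $\mu=\lambda/50$, so that $L/\mu=\kappa$. We show that

$$
D_{ij}\ge\|g_i-g_j\|^2/L+\mu\|x_i-x_j\|^2\qquad\text{for all }i,j.\tag{17}
$$

For $i,j\ge0$, we have $D_{ij}=\frac12(x_i-x_j)^\top A(x_i-x_j)$, and (17) follows from (12).

For the remaining pairs with $i\ne j$, by (16) it suffices to show $D_{ij}\ge\delta/4=16/\lambda$. By (15), $D_{-2,-1}=D_{-1,-2}=\delta/2$. For $j\ge0$ and $i\in\{1,2\}$,

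$$
D_{-i,j}=D_{0j}+i\delta/2-g_j^\top(x_{-i}-x_0)\ge3\delta/8 .
$$

Next, for $j\ge0$, convexity of the quadratic gives $g_0^\top(x_0-x_j)\ge f_0-f_j\ge0$. Therefore

$$
\begin{aligned}
D_{j,-1}&=\tfrac\delta2+(f_j-f_0)+w\,g_0^\top(x_0-x_j)+8e_0^\top(x_0-x_j)\ge\tfrac\delta2-\tfrac{16}\lambda=\tfrac\delta4,\\
D_{j,-2}&=\delta+(f_j-f_0)+g_{-2}^\top(x_0-x_j)\ge\delta-\tfrac1{8\lambda}-\tfrac{24}\lambda\ge\tfrac\delta4 .
\end{aligned}
$$

This proves (17).

Taylor, Hendrickx and Glineur [18] proved that finitely many triples $(x_i,g_i,f_i)$ are interpolated by a $\mu$-strongly convex function with $L$-Lipschitz gradient if and only if, for all $i,j$,

$$
2\Big(1-\frac\mu L\Big)D_{ij}\ge\frac{\|g_i-g_j\|^2}{L}+\mu\|x_i-x_j\|^2-\frac{2\mu}{L}(g_i-g_j)^\top(x_i-x_j).
$$

The last inner product equals $D_{ij}+D_{ji}\ge0$, and $\mu/L\le1/2$. So (17) implies this condition.

Apply the theorem to an increasing sequence of finite index sets that contain $\infty$ and exhaust all indices. The interpolants vanish at $0$, and their gradients are $L$-Lipschitz and vanish at $0$. By Arzelà–Ascoli, a subsequence converges locally uniformly, together with its gradients. The limit $f$ belongs to the same class, interpolates all the data, and has minimum value $0$.

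### L-BFGS follows the orbit

Start L-BFGS on $f$ at $x_{-2}$. For every $k\ge-2$ we have $g_{k+1}^\top s_k=0$. By induction, it therefore suffices to show that the search direction $d_k$ at $x_k$ is a positive multiple of $s_k$. For $k=-2$ this holds by construction.

Let $k\in\{-1,0\}$. The gradient $g_k$ and all stored vectors lie in the plane $\Pi=\operatorname{span}(e_0,e_1)$, so $d_k\in\Pi$. The secant equation gives $y_{k-1}^\top d_k=-s_{k-1}^\top g_k=0$. By (15), $s_k\in\Pi$ is also orthogonal to $y_{k-1}\ne0$. Both $d_k$ and $s_k$ are descent directions, so they are positive multiples of each other.

Let $k\ge1$. Then $g_k$ is orthogonal to every $s_j$ in memory, and to every $y_j$ in memory except $y_{k-1}$. For $j\ge0$ this follows from (14). A pair with $j<0$ is in memory only if $k\le m-1$, and then $g_k=r^ke_{k+1}\perp\Pi$. Hence, for any scaling $\sigma>0$,

$$
\sigma d_k=-g_k+\frac{y_{k-1}^\top g_k}{y_{k-1}^\top s_{k-1}}\,s_{k-1}=-g_k+r^2s_{k-1}=s_k ,
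$$

by (13) and (14).

Every step satisfies $f_k-f_{k+1}=-\frac12g_k^\top s_k$ and $g_{k+1}^\top s_k=0$, so the Wolfe conditions hold for $c_1\le1/2$. The initial gap is $f_{-2}\le65/\lambda\le520pf_0$. The gap after $k$ iterations is $f_{k-2}\ge r^{2k}f_0$. This proves Theorem 2. ∎

The same example gives a lower bound under hypothesis (B). Take $R^2=8G_0/\mu$ and $\varepsilon=G_0/(1040p)$. Then $LR^2/\varepsilon=8320p\kappa$, and the method needs $\Omega(\kappa/m)=\Omega\big(LR^2/(m^2\varepsilon)\big)$ iterations. So, for fixed $m$, the leading terms of both rate-limited bounds in Theorem 1 are sharp.

## 6. What remains open

For the standard scaling and fixed $m$, the worst-case exponent of $\kappa$ lies between $1$ and $3/2$, and that of $1/\varepsilon$ lies between $1$ and $3$. I have not determined either exponent. Proposition 4(b) shows that any excess over $1$ must come from large fluctuations of the scalings $\ell_j$. For the rate-limited rule, the true dependence on the memory lies between $\kappa/m$ and $m\kappa$.
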